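\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbf{B}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Gradient Estimates]{Gradient estimates and a Bernstein theorem for the minimal surface system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior gradient estimate for minimal graphs of any dimension and codimension whose $2$-dilation grows more slowly than the square root of the gradient, and we show that the square root is the sharp threshold. We also prove that an entire minimal graph with bounded $2$-dilation has bounded gradient up to dimension seven, and is a plane up to dimension three.
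\end{abstract}
\maketitle

\section{Introduction}
This paper concerns interior gradient estimates for the minimal surface system
\begin{equation}\label{mss}
\sum_{i,j=1}^n\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_ju^\alpha\big)=0,\qquad g=I_n+(Du)^TDu,\qquad 1\le\alpha\le m,
\end{equation}
where $u$ maps a domain of $\R^n$, $n\ge2$, to $\R^m$. The system says that the graph $M$ of $u$ is a minimal submanifold of $\R^n\times\R^m$. Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the singular values of $Du$. We write $|Du|=\lambda_1$. The quantity
\[
|\wedge^2Du|=\lambda_1\lambda_2
\]
is the \emph{$2$-dilation} of $u$, the largest factor by which $u$ stretches two dimensional area.

In codimension one the $2$-dilation vanishes. In that case the gradient is controlled by the height \cite{BDM}, and entire solutions are affine if $n\le7$ \cite{Ss}. Both statements fail for general systems. They persist when the $2$-dilation is bounded by a sufficiently small constant \cite{W04,DJX}, because $\log\sqrt{\det g}$ is then subharmonic on $M$. That inequality is lost for large constants. To our knowledge, it has been open whether the gradient estimate holds under an arbitrary bound on the $2$-dilation, and what becomes of the Bernstein theorem. We answer both questions. For the gradient estimate, the $2$-dilation need not even be bounded.

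\begin{theorem}\label{main1}
There is $\varepsilon=\varepsilon(n)\in(0,1)$ with the following property. If $u$ is a smooth solution of \eqref{mss} on $B_R(0)\subset\R^n$ and
\begin{equation}\label{hyp}
|\wedge^2Du|\le\varepsilon|Du|^{1/2}+\Lambda
\end{equation}
for some constant $\Lambda\ge0$, then
\begin{equation}\label{est}
|Du(0)|\le C_1\exp\big[C_2(\osc_{B_R}u/R)^2\big],
\end{equation}
where $C_1,C_2$ depend only on $n$ and $\Lambda$. If instead
\begin{equation}\label{hyp2}
|\wedge^2Du|\le\Lambda(1+|Du|)^\theta
\end{equation}
with $0\le\theta<1/2$, then \eqref{est} holds with the power $1/(1-\theta)$ in place of $2$, and with constants depending on $n,\Lambda,\theta$.
\end{theorem}

\begin{theorem}\label{main2}
Let $u:\R^n\to\R^m$ be a smooth entire solution of \eqref{mss} with bounded $2$-dilation. If $n\le7$, then $Du$ is bounded. If $n\le3$, then $u$ is affine.
\end{theorem}

The exponent $1/2$ in Theorem \ref{main1} cannot be raised.

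\begin{theorem}\label{main3}
Let $n\ge4$, $m\ge2$ and $\theta>1/2$. There are $R,\Lambda>0$ and uniformly bounded analytic solutions $u_t:B_R(0)\to\R^m$ of \eqref{mss}, $0<t\le1$, which satisfy \eqref{hyp2} and have $|Du_t(0)|\to\infty$ as $t\to0$.
\end{theorem}

\begin{remark}
For bounded $2$-dilation, that is $\theta=0$, the exponent in Theorem \ref{main1} is linear in the height. This is optimal already in codimension one \cite{F}.
\end{remark}

\begin{remark}
Both dimension restrictions in Theorem \ref{main2} are sharp. For $n\ge8$ there are entire solutions with $m=1$ and unbounded gradient \cite{BDG}. For $n\ge4$ there are smooth entire solutions with bounded gradient which are not affine \cite{DY}. They are asymptotic to the cones of Lawson-Osserman \cite{LO}.
\end{remark}

\begin{remark}
Applied to a gradient map, Theorem \ref{main1} gives a Hessian estimate for the special Lagrangian equation with any phase, under the corresponding condition on the eigenvalues.
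\end{remark}

\begin{remark}
We do not decide whether $\varepsilon$ in \eqref{hyp} may be taken large, or whether the exponent $1/2$ is sharp when $n=3$.
\end{remark}

\medskip
In codimension one, the gradient estimate is due to Finn \cite{F} for $n=2$ and to Bombieri-De Giorgi-Miranda \cite{BDM} for all $n$; see also Trudinger \cite{T}. Gregori \cite{G} treated two dimensional graphs of any codimension. For $n=m=3$, the special Lagrangian examples of Nadirashvili-Vl\u{a}du\c{t} \cite{NV} and Wang-Yuan \cite{WY13} show that some hypothesis is needed. M.-T. Wang \cite{W04} proved the estimate for area decreasing maps, $\lambda_1\lambda_2<1$. As for entire solutions, those with bounded gradient are affine for $n=2$ by Chern-Osserman \cite{CO}, and for $n=3$ by Fischer-Colbrie \cite{FC}. Hasanis, Savas-Halilaj and Vlachos \cite{HSV} studied entire solutions $\R^2\to\R^2$ with bounded Jacobian. The work closest to ours is that of Ding-Jost-Xin \cite{DJX}, who developed the structure theory of minimal graphs with $\lambda_1\lambda_2\le\Lambda$. For every $\Lambda$, they proved that tangent cones at infinity have multiplicity one, and deduced a Liouville theorem. For $\Lambda<\sqrt2$ and $n\le7$, they proved that entire graphs are flat.

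The proof of Theorem \ref{main1} follows the scheme which Bhattacharya \cite{Bh}, after Wang-Yuan \cite{WY14}, used for the Lagrangian mean curvature equation. A logarithmic slope $b$ satisfies a Jacobi inequality on the graph. The mean value inequality bounds $b$ by its integral. A divergence structure and the Jacobi inequality reduce that integral to the volume, and then to the height. The difficulty here is to find $b$. The Laplacian of the Jacobian $J=(\det g)^{-1/2}$ contains terms of no sign which involve the second fundamental form in the normal directions other than the steepest one. Where the graph is steep, the harmonic map $y:M\to\R^m$ has almost rank one. Sampson's theorem \cite{Sa}, that a harmonic map of rank one has its image in a geodesic, suggests applying the Bochner formula to $Q=|\wedge^2dy|_g^2$. This produces exactly the missing positive terms, and $J-Q$ turns out to be superharmonic where the graph is steep. Condition \eqref{hyp} is what makes $Q$ small compared with $J$. For bounded $2$-dilation, the same computation gives a stability inequality whose constant tends to the sharp one as the slope tends to infinity. This leads to Theorem \ref{main2}.

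Section two fixes notation and records the divergence structure. Section three contains the Jacobi inequality. Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in sections four, five and six respectively.

\section{Preliminaries}

\subsection{Notations}
Points of $\R^n\times\R^m$ are written $p=(x,y)$. Balls in $\R^n$ are denoted by $B_r$, and balls in $\R^{n+m}$ by $\BB_r$. The symbol $D$ is the Euclidean derivative, while $\nabla$ and $\Delta$ refer to the metric $g$ of $M$. We set
\[
v=\sqrt{\det g},\qquad J=1/v,\qquad dv_g=v\,dx .
\]
Integrals over subsets of $M$ are taken with respect to $dv_g$. Adding zero components to $u$, we may assume $m\ge n$.

At a given point choose orthonormal bases $E_i$ of $\R^n$ and $E'_\alpha$ of $\R^m$ with $Du\,E_i=\lambda_iE_i'$. Put $\lambda_\alpha=0$ for $\alpha>n$, and
\[
c_\alpha=(1+\lambda_\alpha^2)^{-1/2},\quad s_\alpha=\lambda_\alpha c_\alpha,\quad e_i=c_iE_i+s_iE'_i,\quad \nu_\alpha=-s_\alpha E_\alpha+c_\alpha E'_\alpha .
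\]
Then $e_i$ and $\nu_\alpha$ are orthonormal tangent and normal frames. Let $e^i$ be the coframe dual to $e_i$, let $A$ be the second fundamental form, and let $h_{\alpha ij}=\langle A(e_i,e_j),\nu_\alpha\rangle$. We write
\[
|A'|^2=\sum_{\alpha\ge2}\sum_{i,j}h_{\alpha ij}^2 .
\]
The coordinates $y^\alpha=y\cdot E'_\alpha$ are harmonic on $M$, and at the given point
\begin{equation}\label{dy}
dy^\alpha=s_\alpha e^\alpha,\qquad \nabla^2y^\alpha=c_\alpha h_\alpha .
\end{equation}
A $1$-form or $2$-form $\omega$ on $M$ is also a form in the variable $x$, and its Euclidean norm satisfies
\begin{equation}\label{norms}
|\omega|_g\le|\omega|\le v|\omega|_g .
\end{equation}

\subsection{The Laplacian of the Jacobian and the mean value inequality}
Since $J=dx_1\wedge\dots\wedge dx_n(e_1,\dots,e_n)$ for a positively oriented frame, the Codazzi equations give the standard formula (see \cite{FC,W03})
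\begin{equation}\label{DJ}
\Delta J=-J|A|^2+J\sum_k\sum_{i\ne j}\lambda_i\lambda_j\,(h_{iik}h_{jjk}-h_{ijk}h_{jik}).
\end{equation}
If $f\ge0$ is smooth and subharmonic on $M$, and $M$ has no boundary in $\BB_\rho$, then for $0<\sigma<\rho$
\begin{equation}\label{mono}
\rho^{-n}\int_{M\cap\BB_\rho}f-\sigma^{-n}\int_{M\cap\BB_\sigma}f\ \ge\ \frac12\int_\sigma^\rho r^{-n-1}\int_{M\cap\BB_r}(r^2-|p|^2)\Delta f\,dr ;
\end{equation}
see \cite{MS} and \cite[Chapter 1]{CM}. If $0\in M$, this gives the mean value inequality
\begin{equation}\label{mvi}
f(0)\le\frac1{|B_\rho|}\int_{M\cap\BB_\rho}f .
\end{equation}

\subsection{The divergence structure}
Let $X=v\,Du\,g^{-1}$, an $m\times n$ matrix. By \eqref{mss} its rows are divergence free. The colon denotes the inner product of matrices.

\begin{lemma}\label{flux}
Suppose \eqref{hyp} holds with $\varepsilon\le1$. Then we have the following.
\begin{enumerate}
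\item $\lambda_1\le v\le C(1+\lambda_1)$ and $|X|\le C(1+\lambda_1\lambda_2)$, where $C=C(n,\Lambda)$.
\item $|XD\varphi|\le v|\nabla\varphi|$ for every function $\varphi$.
\item Let $Y:\R^m\to\R^m$ be smooth, with $DY$ symmetric and nonnegative. Then $X:D(Y(u))\ge0$. At points where $DY(u)\ge\kappa I$ and $\lambda_1\ge1$, we have $X:D(Y(u))\ge\kappa v/2$. For Lipschitz $\eta$ with compact support,
\begin{equation}\label{ibp}
\int\eta\,X:D(Y(u))\,dx=-\int Y(u)\cdot XD\eta\,dx .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{hyp}, $\lambda_2\le1+\Lambda$, which gives the bound on $v$. The singular values of $X$ are $v\lambda_ic_i^2$. They are at most $C$ for $i=1$, and at most $C(1+\lambda_1)\lambda_2$ for $i\ge2$. This proves (1). Properties (2) and (3) follow from
\[
XD\varphi=v\,dy(\nabla\varphi),\qquad X:D(Y(u))=v\sum_is_i^2\,\langle DY(u)E_i',E_i'\rangle,
\]
and from $\operatorname{div}X=0$.
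\end{proof}

We will often take
\[
Y_0(y)=\frac y{\sqrt{1+|y|^2}},\qquad\text{for which}\quad |Y_0|\le\min(1,|y|),\quad DY_0\ge(1+|y|^2)^{-3/2}I .
\]

\section{The Jacobi inequality}
Define the smooth function
\[
Q=\sum_{\alpha<\beta}|dy^\alpha\wedge dy^\beta|_g^2=\sum_{i<j}s_i^2s_j^2\le n^2\lambda_2^2 .
\]
It does not depend on the choice of orthonormal coordinates in $\R^m$.

\begin{lemma}\label{bochner}
Let $u$ be a smooth solution of \eqref{mss}. At any point where $\lambda_1\ge1\ge\lambda_2$, we have
\begin{align}
\Delta Q&\ge\frac1{4n}|A'|^2-C\lambda_2|A||A'|-C\lambda_2^2|A|^2,\label{DQ}\\
\Delta(J-Q)&\le-(J-C_0\lambda_2^2)|A|^2,\label{DPhi}
\end{align}
where $C$ and $C_0$ depend only on $n$.
\end{lemma}
\begin{proof}
Fix the bases adapted to the point, and put $\omega^{\alpha\beta}=dy^\alpha\wedge dy^\beta$. Since $y^\alpha$ is harmonic, the rough Laplacian of $dy^\alpha$ is $\operatorname{Ric}(dy^\alpha)$. By the Gauss equation, $|\operatorname{Ric}|\le|A|^2$. Thus
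\[
\Delta\omega^{\alpha\beta}=\operatorname{Ric}(dy^\alpha)\wedge dy^\beta+dy^\alpha\wedge\operatorname{Ric}(dy^\beta)+2\sum_k\nabla_kdy^\alpha\wedge\nabla_kdy^\beta .
\]
For $\alpha<\beta$ we have $\beta\ge2$. Hence, by \eqref{dy}, $|\omega^{\alpha\beta}|\le\lambda_2$, and the last sum has norm at most $C|A||A'|$. Also $\omega^{\alpha\beta}=0$ at the point if $\beta>n$. Therefore
\begin{equation}\label{b1}
\frac12\Delta Q\ge\sum_{\beta\ge2}|\nabla\omega^{1\beta}|^2-C\lambda_2^2|A|^2-C\lambda_2|A||A'| .
\end{equation}
Again by \eqref{dy},
\[
\nabla_k\omega^{1\beta}=s_1c_\beta\sum_{l\ge2}h_{\beta kl}\,e^1\wedge e^l+c_1s_\beta\sum_lh_{1kl}\,e^l\wedge e^\beta .
\]
As $s_1^2c_\beta^2\ge1/4$ for $\beta\ge2$, we get
\[
|\nabla\omega^{1\beta}|^2\ge\frac18\sum_k\sum_{l\ge2}h_{\beta kl}^2-s_\beta^2|A|^2 .
\]
The matrix $h_\beta$ is symmetric and trace free, so $h_{\beta11}^2\le(n-1)\sum_{l\ge2}h_{\beta ll}^2$ and
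\[
|h_\beta|^2\le n\sum_k\sum_{l\ge2}h_{\beta kl}^2 .
\]
Summing over $\beta\ge2$ and inserting the result in \eqref{b1} gives \eqref{DQ}.

In \eqref{DJ} we have $J\lambda_i\lambda_j\le\lambda_2$ for $i\ne j$, and each product contains a factor with normal index at least $2$. Hence
\[
\Delta J\le-J|A|^2+C\lambda_2|A||A'| .
\]
Subtracting \eqref{DQ} and using Young's inequality, we obtain \eqref{DPhi}.
\end{proof}

\begin{proposition}\label{jacobi}
There is $\varepsilon(n)>0$ such that, if a smooth solution of \eqref{mss} satisfies \eqref{hyp}, then there is a smooth function $b>0$ on $M$ with
\begin{equation}\label{J}
|b-\log v|\le C(n,\Lambda),\qquad \Delta b\ge|\nabla b|^2+\frac12|A|^2\,\mathbf 1_{\{b\ge1\}} .
\end{equation}
The value of $b$ at a point is determined by $n$, $\Lambda$ and the singular values there.
\end{proposition}
\begin{proof}
Let $\varepsilon\le1/2$, $L=\max(1,2\Lambda^2/\varepsilon^2)$ and $4\delta=(1+L^2)^{-n/2}$. On the open set $U=\{J<4\delta\}$ we have $\lambda_1>L$, and \eqref{hyp} gives
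\[
\lambda_2^2\le\frac{2\varepsilon^2}{\lambda_1}+\frac{2\Lambda^2}{\lambda_1^2}\le\frac{3\varepsilon^2}{\lambda_1}\le1 .
\]
Consequently, on $U$,
\begin{equation}\label{Jl}
J\ge2^{-n/2}/\lambda_1,\qquad\lambda_2^2\le3\cdot2^{n/2}\varepsilon^2J .
\end{equation}
Fix $\varepsilon(n)$ so small that $\max(C_0,n^2)\lambda_2^2\le J/2$ on $U$. By \eqref{DPhi}, the function $\Phi=J-Q$ then satisfies
\[
J/2\le\Phi\le J,\qquad\Delta\Phi\le-\tfrac12|A|^2\Phi\qquad\text{on }U .
\]
Choose a smooth, concave, nondecreasing function $\Theta$ with $\Theta(s)=s$ for $s\le1/2$ and $\Theta(s)=\Theta(1)<1$ for $s\ge1$. Set $\phi=\Theta(\Phi/\delta)$ on $U$, and $\phi=\Theta(1)$ elsewhere. Since $\phi=\Theta(1)$ wherever $J\ge2\delta$, the function $\phi$ is smooth on $M$. It is superharmonic and comparable to $J$. Where $\phi<1/2$ we have $\phi=\Phi/\delta$, so $\Delta\phi\le-\frac12|A|^2\phi$. Now $b=-\log\phi$ satisfies \eqref{J}.
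\end{proof}

\subsection{The integral Jacobi inequality}
Let $\eta$ be Lipschitz with compact support in $M$. We multiply \eqref{J} by $\eta^2$, integrate by parts, and use $2|\eta||\nabla\eta||\nabla b|\le\frac12\eta^2|\nabla b|^2+2|\nabla\eta|^2$. This gives
\begin{equation}\label{IJ}
\int_M\eta^2\big(|\nabla b|^2+|A|^2\mathbf 1_{\{b\ge1\}}\big)\le4\int_M|\nabla\eta|^2 .
\end{equation}

\section{Gradient Estimates}
\begin{proof}[Proof of Theorem \ref{main1}]
After scaling and translating, assume $R=4$ and $u(0)=0$, and put $H=\osc_{B_4}u$. Condition \eqref{hyp2} with $\theta<1/2$ implies \eqref{hyp} with a larger $\Lambda$. If only \eqref{hyp} is assumed, set $\theta=1/2$. In both cases Proposition \ref{jacobi} applies, and Lemma \ref{flux} gives $|X|\le Cv^\theta$.

\smallskip
\emph{Step 1.} The function $b$ is positive and subharmonic. By \eqref{mvi},
\[
b(0)\le C\int_{B_1\cap\{|u|<1\}}b\,v\,dx .
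\]

\emph{Step 2.} We bound this integral by the volume. Take $\eta\in C_0^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Where $\lambda_1\le1$ we have $bv\le C$. Lemma \ref{flux}, with the test function $\eta b$ in \eqref{ibp}, gives
\[
\int_{B_1\cap\{|u|<1\}}b\,v\,dx\le C+C\int\eta b\,X:D(Y_0(u))\,dx\le C+C\int_{B_2}\big(v|\nabla b|+b|X|\big)dx .
\]
Here $b|X|\le C(1+\log v)v^{1/2}\le Cv$. Applying \eqref{IJ} with a cutoff which depends only on $x$, we also have
\[
\int_{B_2}v|\nabla b|\,dx\le\int_{B_2}(1+|\nabla b|^2)v\,dx\le C\int_{B_3}v\,dx .
\]
Hence $b(0)\le C\int_{B_3}v\,dx$.

\smallskip
\emph{Step 3.} We bound the volume by the height. Take $\eta\in C_0^\infty(B_4)$ with $0\le\eta\le1$ and $\eta=1$ on $B_3$, and let $I=\int\eta^2v\,dx$. We use Lemma \ref{flux} with $Y(y)=y$. Since $\eta\le\eta^{2\theta}$,
\[
I\le C+2\int\eta^2X:Du\,dx\le C+CH\int\eta\,v^\theta dx\le C+CH\,I^\theta .
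\]
Thus $I\le C(1+H^{1/(1-\theta)})$. Finally $\log|Du(0)|\le\log v(0)\le b(0)+C\le CI$, and the theorem follows on exponentiating.
\end{proof}

\section{Entire solutions}
In this section $\mathcal M$ is the class of graphs of smooth entire solutions with $\lambda_1\lambda_2\le\Lambda$. It is invariant under translations, dilations and $O(n)\times O(m)$. Constants may depend on $n,m,\Lambda$. By Lemma \ref{flux}, $|X|\le C$.

\subsection{Blowing down}
For $M\in\mathcal M$ and any ball $\BB_r(p)$, we have
\begin{equation}\label{area}
\int_{M\cap\BB_r(p)}1\le Cr^n,\qquad\int_{M\cap\BB_r(p)}\big(|\nabla b|^2+|A|^2\mathbf 1_{\{b\ge1\}}\big)\le Cr^{n-2}.
\end{equation}
The volume bound is known \cite{DJX}. To see it, reduce to $p=0$, $r=1$, and apply Lemma \ref{flux}(3) with $Y_0$ and a cutoff on $B_2$. The second bound then follows from \eqref{IJ}.

\begin{lemma}\label{dich}
If $M\in\mathcal M$ is the graph of $u$ and $Du$ is unbounded, then $r^{-n}\int_{M\cap\BB_r}J\to0$ as $r\to\infty$.
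\end{lemma}
\begin{proof}
We may assume $u(0)=0$. Suppose the conclusion fails. Then there are $\kappa>0$ and $r_j\to\infty$ such that the maps $u_j(x)=u(r_jx)/r_j$, with graphs $M_j$, satisfy $|B_1\cap\{|u_j|<1\}|\ge\kappa$. We will show that $Du$ is bounded.

\smallskip
\emph{Step 1.} The function $\phi=e^{-b}\in(0,1)$ is superharmonic. So $f=(1-\phi)^2$ is bounded and $\Delta f\ge2|\nabla\phi|^2$. By \eqref{area}, the right side of \eqref{mono} stays bounded as $\rho\to\infty$. Its part over $2R<r<3R$ dominates $cR^{2-n}\int_{M\cap\BB_R}|\nabla\phi|^2$, which therefore tends to zero as $R\to\infty$. After rescaling,
\begin{equation}\label{decay}
\int_{M_j\cap\BB_R}|\nabla\phi|^2\to0\qquad\text{for every fixed }R .
\end{equation}

\emph{Step 2.} We show that $|u_j|$ is bounded on most of $B_3$. As $\phi$ is comparable to $J$, \eqref{area} gives $|B_1\cap\{|u_j|<1,\ \phi<2\tau\}|\le C\tau$. Fix $\tau>0$ so that this is at most $\kappa/2$. For an integer $t\ge2$ put
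\[
\psi_j=\min\big(1,(\phi/\tau-1)_+\big)\cdot\min\big(1,(2-2|u_j|/t)_+\big).
\]
Then $\psi_j=1$ on a subset of $B_1$ of measure at least $\kappa/2$. On the set $\{\phi\ge\tau\}$ we have $v\le C(\tau)$, and $|\nabla|y||\le1$ on $M_j$. So \eqref{norms}, \eqref{area} and \eqref{decay} give
\[
\int_{B_3}|D\psi_j|\,dx\le\frac1\tau\int_{M_j\cap\BB_{t+3}}|\nabla\phi|+\frac{C(\tau)}t=o(1)+\frac{C(\tau)}t .
\]
The Poincar\'e inequality in $B_3$, applied to $1-\psi_j$, yields
\begin{equation}\label{small}
|B_3\cap\{|u_j|>t\}|\le C(\kappa)/t+o(1)\qquad\text{as }j\to\infty .
\end{equation}

\emph{Step 3.} Suppose $\sup_{B_1}|u_j|>4t$. Since $u_j(0)=0$, there are points of $M_j$ over $B_1$ with $|y|=2t+1,2t+3,\dots,4t-1$. The unit balls about these $t$ points are disjoint, so by \eqref{mvi}
\[
\int_{B_2\cap\{2t<|u_j|<4t\}}v\,dx\ge t\,|B_1| .
\]
Let $Y(y)=\gamma(|y|)y/|y|$, where $\gamma$ is smooth and nondecreasing, $\gamma=0$ on $[0,t]$, $\gamma(s)=s-t$ on $[2t,4t]$, and $\gamma\le4t$. Then $DY\ge0$, and $DY\ge\frac12I$ for $2t<|y|<4t$. By Lemma \ref{flux}(3) with a cutoff on $B_3$, the last integral is at most $Ct\,|B_3\cap\{|u_j|>t\}|$, with $C$ independent of $t$. This contradicts \eqref{small} once $t$ is fixed large enough and $j$ is large.

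Hence $|u_j|\le4t$ on $B_1$ for large $j$. By Theorem \ref{main1}, the gradients $Du_j$ are uniformly bounded on $B_{1/2}$. So $Du$ is bounded on $\R^n$.
\end{proof}

\subsection{Vertical limits}
Let $\mathcal V$ be the class of nonzero varifold limits $V$ of sequences $M_j\in\mathcal M$ such that
\begin{equation}\label{vert}
\int_{M_j\cap\BB_R}J\to0\qquad\text{for every }R .
\end{equation}
We use the following standard consequences of \eqref{area} and Allard's compactness and regularity theorems \cite{A,Si}. Each $V\in\mathcal V$ is a stationary integral varifold. The $M_j$ converge to $\spt V$ locally in Hausdorff distance. Near a point where $V$ has density one, they converge smoothly with multiplicity one; we call such points \emph{regular}. By a diagonal argument, $\mathcal V$ contains all tangent cones of its elements.

Call a plane \emph{vertical} if it has the form $P\times\R\xi$, where $P$ is a hyperplane of $\R^n$ and $\xi\in\R^m$ is a unit vector. When $J\to0$ we have $\lambda_1\to\infty$ and $\lambda_2\le\Lambda/\lambda_1\to0$. So almost every tangent plane of $V\in\mathcal V$ is vertical.

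The next lemma uses the $L^2$ curvature bound along one dimensional slices, in the spirit of Schoen-Simon \cite{SS}. Suppose that a cone $V\in\mathcal V$ is invariant under translations by an $(n-1)$-dimensional subspace $S\subset\R^{n+m}$. Then $V=S\times W$, where $W$ is a finite union of rays in $S^\perp$ with multiplicities. Let $J_S\le1$ be the Jacobian of the orthogonal projection $M_j\to S$. For $z\in S$ let
\[
\Sigma_j(z)=\{w\in S^\perp:\ |w|<2,\ z+w\in M_j\}.
\]

\begin{lemma}\label{slice}
There are sets $Z_j\subset S\cap\BB_{1/2}$, of at least half the measure, with the following properties. For $z\in Z_j$, the slice $\Sigma_j(z)$ is a smooth $1$-manifold. Each of its components of length at least $1/2$ is within $o(1)$, in $C^1$, of a diameter of $S^\perp\cap\BB_2$. Along these components $J\to0$ and $J_S\to1$. All of this is uniform in $z\in Z_j$ as $j\to\infty$.
\end{lemma}
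\begin{proof}
By \eqref{vert} and varifold convergence, $\int_{M_j\cap\BB_3}(J+1-J_S)\to0$. By Sard's theorem, the coarea formula and \eqref{area}, we can choose $Z_j$ to consist of regular values $z$ for which
\[
\int_{\Sigma_j(z)}\big(1+|\nabla b|^2+|A|^2\mathbf 1_{\{b\ge1\}}\big)ds\le C,\qquad\int_{\Sigma_j(z)}(J+1-J_S)\,ds=o(1).
\]
Consider components of length at least $1/2$. On them the minimum of $J$ tends to zero, while the oscillation of $b$ is bounded. Hence $b\to\infty$ and $J\to0$ uniformly. It follows that $\int|A|^2ds\le C$, so the tangent plane of $M_j$ is uniformly $C^{1/2}$ in arclength. Therefore $J_S\to1$ uniformly, and the unit tangent of the slice is uniformly $C^{1/2}$ too.

Any sequence of such components thus subconverges in $C^1$ to a unit speed $C^1$ curve in $\spt W$. Such a curve is a segment of a line through the origin. In particular the components are not closed for large $j$. So they end on $\{|w|=2\}$, and the limit is a diameter.
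\end{proof}

The following lemma is close to the multiplicity one theorem of \cite{DJX}. We give a direct proof based on \eqref{area}.

\begin{lemma}\label{slab}
If a cone $V\in\mathcal V$ is invariant under translations by a hyperplane $S$ of $\R^n\times\{0\}$, then $V$ is a plane of multiplicity one.
\end{lemma}
\begin{proof}
Write $x=(x_1,x')$ and $S=\{x_1=0,\ y=0\}$. The tangent planes of $V=S\times W$ are vertical, so $W\subset\{0\}\times\R^m$. Let $q$ be the number of rays of $W$, counted with multiplicity. By stationarity it suffices to exclude $q\ge3$. Suppose $q\ge3$. We omit the index $j$ on $u_j$ and on quantities built from it.

Let $B'$ be the unit ball in $x'$. There are $\epsilon_j\to0$ such that the part of $M_j$ with $|x'|\le1$, $|x_1|\le2$, $|y|\le2$ lies in $\{|x_1|<\epsilon_j\}$. We work in the slab $\Omega_j=(-\epsilon_j,\epsilon_j)\times B'$.

\smallskip
\emph{Step 1.} We build a function which counts sheets. Fix $\tau\in(0,1/2)$. Let $\beta\ge0$ be smooth, supported in $(0,\tau)$, with $\int\beta=1$. Let $\chi$ be a smooth function of $b$ with $0\le\chi\le1$, equal to $0$ for $b\le1$ and to $1$ for $b\ge2$. Put $T=J\partial_1u$. Its components are $dy^\alpha\wedge dx_2\wedge\dots\wedge dx_n$ evaluated on the oriented tangent plane. So $|T|\le1$ and $|\nabla T|\le C|A|$. Moreover $J_S^2=J^2+|T|^2$, so $\chi|T|^2\to1$ in measure on $M_j$. Define
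\[
\omega=\beta(|u|)\,\chi\,T\cdot du=\sum_l\omega_l\,dx_l,\qquad\zeta(x)=\int_{-\epsilon_j}^{x_1}\omega_1(t,x')\,dt,\qquad\zeta_+(x')=\zeta(\epsilon_j,x').
\]
Note that $\omega_1=\beta\chi|T|^2v\ge0$, and that $\omega=0$ on the faces $x_1=\pm\epsilon_j$. By \eqref{norms} and \eqref{area},
\[
\int_{\Omega_j}|d\omega|\,dx\le C(\tau)\int_{M_j\cap\BB_3}\big(1+|\nabla b|+|A|\mathbf 1_{\{b\ge1\}}\big)\le C(\tau).
\]
For every $l$ we have $\partial_l\zeta=\omega_l+\int_{-\epsilon_j}^{x_1}(\partial_l\omega_1-\partial_1\omega_l)\,dt$. Hence
\begin{equation}\label{zeta}
\int_{\Omega_j}|D\zeta-\omega|\,dx\le C(\tau)\epsilon_j,\qquad\int_{B'}|D\zeta_+|\,dx'\le C(\tau).
\end{equation}
Varifold convergence shows that $\zeta_+\to q$ weakly as measures on $B'$. By \eqref{zeta}, the convergence is strong in $L^1(B')$.

\smallskip
\emph{Step 2.} Let $G(s)=(1-|s-2|)_+$. Let $\varphi\in C_0^\infty(B')$ satisfy $0\le\varphi\le1$ and $\varphi=1$ for $|x'|\le1/2$. Consider
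\[
I_j=\int_{\Omega_j}\varphi\,G(\zeta)\,X:D(Y_0(u))\,dx .
\]
We integrate by parts, using $\operatorname{div}X=0$, $|X|\le C$ and $G(0)=0$:
\[
I_j\le C\int_{B'}G(\zeta_+)\,dx'+C\epsilon_j+C\int_{\Omega_j}|Y_0(u)||D\zeta|\,dx .
\]
The first term tends to zero, because $G(q)=0$. On the support of $\omega$ we have $|Y_0(u)|\le\tau$. Also $\int_{\Omega_j}|\omega|\,dx\le\int_{\Omega_j}\beta(|u|)v\,dx\le q|B'|+o(1)$. So \eqref{zeta} gives
\[
\limsup_jI_j\le Cq\,\tau,\qquad\text{with $C$ independent of $\tau$.}
\]

\emph{Step 3.} We bound $I_j$ from below. Take $x'\in Z_j$ with $\zeta_+(x')>0$. For large $j$, the set of such $x'$ has measure bounded below by a constant depending only on $n$. The slice $\Sigma_j(x')$ is part of the curve $t\mapsto(t,u(t,x'))$, and it meets $\{|y|<\tau\}$. Let $\sigma$ be the first component, in order of increasing $t$, which does so. It is not closed, so its length exceeds $1/2$. By Lemma \ref{slice}, $\sigma$ is close to a diameter of the ball $\{|y|<2\}$ in $\R^m$, and $\chi=1$, $|T|=1-o(1)$ along it. As $\omega_1=\beta\chi|T||\partial_1u|$, the function $\zeta$ increases from $0$ to $2+o(1)$ along $\sigma$.

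Thus $G(\zeta)=1-o(1)$ on the outgoing part of $\sigma$ where $\tau\le|y|\le1$. On that part, Lemma \ref{flux} gives $X:D(Y_0(u))\ge cv\ge c|\partial_1u|$. The integrand of $I_j$ is nonnegative everywhere. Integrating in $t$ and then in $x'$, we get $\liminf I_j\ge c(n)>0$. For small $\tau$ this contradicts Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\begin{proposition}\label{cones}
If $n\le7$, every cone in $\mathcal V$ is a plane of multiplicity one.
\end{proposition}
\begin{proof}
We use Federer's dimension reduction. The spine of a cone is the subspace of translations which leave it invariant. If the proposition fails, choose a counterexample $V=\lim M_j$ whose spine $S$ has the largest possible dimension $k$. A tangent cone at a point of $\spt V\setminus S$ belongs to $\mathcal V$ and has a larger spine. So all such points are regular. If $k=n$, then $V$ is a multiple of a vertical plane, and Lemma \ref{slab} gives a contradiction. Hence $k\le n-1$.

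\smallskip
\emph{Step 1.} Let $N$ be a component of $\spt V\setminus S$. It is invariant under dilations and under translations by $S$, so $S\subset\overline N$. Near compact subsets of $N$ the convergence is smooth and the limiting tangent planes are vertical. So $\lambda_1\to\infty$ and $\lambda_2\to0$ uniformly, $A$ is bounded, and $Q\to0$ in $C^2$. By \eqref{DQ}, $|A'|\to0$. By \eqref{dy}, $|\nabla^2y|\le c_1|A|+|A'|\to0$. Hence $dy$ is parallel on $N$, and its image is a fixed line $\R\xi_N$, with $|\xi_N|=1$. Since $0\in\overline N$ and the tangent planes are vertical,
\begin{equation}\label{N}
N\subset\R^n\times\R\xi_N,\qquad\xi_N\text{ is tangent to }N\text{ everywhere}.
\end{equation}

\emph{Step 2.} Suppose $S\subset\R^n\times\{0\}$. By Lemma \ref{slab}, $k\le n-2$. If $p\in N$ lies outside $S\oplus\R\xi_N$, the line $p+\R\xi_N$ avoids $S$, so it stays in $N$ by \eqref{N}. Such points are dense in $N$. Thus $\overline N$ is invariant under translation along $\xi_N$. It is smooth at the point $(0,\xi_N)$, hence at the origin, and so it is a vertical plane.

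As $V$ is a counterexample, it contains two such planes $P_1\times\R\xi_1$ and $P_2\times\R\xi_2$, which meet exactly in $S$. Then $\xi_1\ne\pm\xi_2$, because $S\subset\R^n\times\{0\}$, and $P_1\ne P_2$, because $k\le n-2$. For $a=1,2$, consider the part of $M_j\cap\{y\cdot\xi_a=1\}$ near the regular point $(0,\xi_a)$. Its projection to $\R^n$ converges in $C^1$ to a disc about the origin in $P_a$. By transversality the two projections intersect for large $j$. At a common point, $u_j$ is close to both $\xi_1$ and $\xi_2$, which is absurd.

\smallskip
\emph{Step 3.} We are left with the case $S\not\subset\R^n\times\{0\}$. By \eqref{N}, all the $\xi_N$ agree up to sign with one vector $\xi$. This vector is tangent to the stationary varifold $V$ almost everywhere, so $\xi\in S$. Therefore $V=S\times W$, where $W$ is a cone of dimension $d=n-k\le6$ in a subspace $\Pi\subset\R^n$ of dimension $d+1$. Away from the origin, $W$ is smooth and has multiplicity one.

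Suppose $d=1$. Then $W$ has at least three rays, and two of them are not collinear. Let $z\in Z_j$. By smooth convergence, $\Sigma_j(z)$ contains an arc close to the part $1/2\le|w|\le3/2$ of each ray. By Lemma \ref{slice}, it therefore has two components which are close to two different diameters in the plane $\Pi$. Their projections to $\Pi$ must cross. But the projection $\Sigma_j(z)\to\Pi$ is injective, since $M_j$ is a graph and the remaining $x$ coordinates are fixed by $z$. This is a contradiction.

Suppose $2\le d\le6$. Near compact subsets of $\spt V\setminus S$ we have $J\to0$ uniformly on $M_j$. By \eqref{Jl}, $\lambda_2\le\Lambda/\lambda_1\le CJ$ there. So \eqref{DPhi} shows that the positive function $\Phi=J-Q\le J$ satisfies
\[
\Delta\Phi\le-(1-CJ)|A|^2\Phi .
\]
Multiplying by $\eta^2/\Phi$ and integrating by parts gives $\int(1-CJ)|A|^2\eta^2\le\int|\nabla\eta|^2$, for $\eta$ supported in that region. In the limit,
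\[
\int|A|^2\eta^2\le\int|\nabla\eta|^2\qquad\text{on }\spt V\setminus S .
\]
Using product test functions which vary slowly along $S$, we see that $W$ is a stable hypercone in $\Pi$. Simons' theorem \cite{Ss} states that a stable minimal hypercone of dimension $2\le d\le6$ with smooth connected link is a hyperplane. So each component of $W$ is a hyperplane. Two hyperplanes of $\Pi$ meet away from the origin, so there is only one. Then $V$ is a plane of multiplicity one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $n\le7$ and $u(0)=0$, and suppose $Du$ is unbounded. By \eqref{area} and the monotonicity formula, $M/r_j$ converges to a nonzero cone for some $r_j\to\infty$. This cone belongs to $\mathcal V$ by Lemma \ref{dich}. By Proposition \ref{cones}, it is a plane of multiplicity one. Thus the volume ratio of $M$ at infinity is one, and the equality case of the monotonicity formula shows that $M$ is a plane. This contradicts the unboundedness of $Du$.

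For $n\le3$ we then apply the theorem of Chern-Osserman \cite{CO} and Fischer-Colbrie \cite{FC}: a smooth entire solution of \eqref{mss} with bounded gradient is affine when $n=2$ or $n=3$.
\end{proof}

\section{Counterexamples}
As in \cite{NV,WY13}, we solve a Cauchy problem for a minimal graph and then view the graph over a different plane. Here we must also arrange that the Jacobian of the new projection vanishes to a prescribed order. In this section $\Delta_0$ is the Euclidean Laplacian, and subscripts on functions denote partial derivatives.

\begin{lemma}\label{jet}
Let $\mathcal L=g^{ij}\partial_{ij}+\beta^i\partial_i$ have analytic coefficients near $0$, with $g^{ij}(0)=\delta_{ij}$. Let $p$ be a homogeneous polynomial of degree $\ell\ge2$, and let $w$ be analytic with $\mathcal Lw=\Delta_0p+O(|z|^{\ell-1})$. Suppose that on a coordinate hyperplane, $w-p$ is $O(|z|^{\ell+1})$ and its normal derivative is $O(|z|^\ell)$. Then $w=p+O(|z|^{\ell+1})$.
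\end{lemma}
\begin{proof}
We have $\mathcal L(w-p)=O(|z|^{\ell-1})$. If the lowest nonzero homogeneous part of $w-p$ had degree at most $\ell$, it would be a harmonic polynomial with zero Cauchy data. Such a polynomial vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By adding dummy variables and zero components, it suffices to treat $n=4$ and $m=2$. Fix an integer $d\ge2$ with $\frac12+\frac1{2d}\le\theta$. Write $z=(z_1,z')\in\R^4$ and $\rho^2=z_2^2+z_3^2$, and let
\begin{gather*}
P=z_2^2+z_3^2-2z_4^2,\qquad F=\operatorname{Re}(z_2+iz_3)^d,\\
K=\rho^{2d}+\delta\operatorname{Re}\big[(z_1+iz_2)^{2d}+(z_4+iz_2)^{2d}\big].
\end{gather*}
The polynomials $P$ and $F$ are harmonic, and $K$ is even in $z_1$. On the unit sphere, the real part of the bracket is positive near $\{\rho=0\}$. So for a small fixed $\delta>0$ we have $K\ge c|z|^{2d}$. Moreover
\begin{equation}\label{K}
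\Delta_0K=4d^2\rho^{2d-2}=2\,D^2P(DF,DF).
\end{equation}

\emph{Step 1.} The graph of a map $(a,f)$ into $\R^2$ is minimal if and only if
\begin{equation}\label{nd}
g^{ij}a_{ij}=g^{ij}f_{ij}=0,\qquad g_{ij}=\delta_{ij}+a_ia_j+f_if_j .
\end{equation}
By the Cauchy-Kovalevskaya theorem, \eqref{nd} has a local analytic solution $(a^0,f^0)$ in the three variables $z'$, with the same Cauchy data as $(P,F)$ on $\{z_4=0\}$. Next let $(a,f)$ be the local analytic solution in four variables with
\[
(a,f)=(a^0,f^0),\qquad(a_1,f_1)=(K,F)\qquad\text{on }\{z_1=0\}.
\]
Applying Lemma \ref{jet} first to $(a^0,f^0)$ and then to $(a,f)$, we get
\[
a=P+O(|z|^3),\qquad f=F+O(|z|^{d+1}).
\]
On $\{z_1=0\}$, and for $k,l\ge2$, we have $g_{1k}=O(|z|^{2d-1})$, and $g_{kl}$ is the metric $g^0$ of $(a^0,f^0)$. Hence $g^{1k}=O(|z|^{2d-1})$ and $g^{kl}-(g^0)^{kl}=O(|z|^{4d-2})$. Subtracting the equations for $(a^0,f^0)$ from \eqref{nd}, we find
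\begin{equation}\label{data}
a_{11}=O(|z|^{4d-2}),\qquad f_{11}=O(|z|^{3d-2})\qquad\text{on }\{z_1=0\}.
\end{equation}

\emph{Step 2.} Differentiating \eqref{nd} in $z_1$, we see that $w=a_1$ and $\psi=f_1$ satisfy
\begin{align*}
g^{ij}\psi_{ij}&=2g^{ik}g^{jl}(a_kw_l+f_k\psi_l)f_{ij},\\
g^{ij}w_{ij}-2g^{ik}g^{jl}a_ka_{ij}\,w_l&=2g^{ik}g^{jl}f_k\psi_l\,a_{ij}.
\end{align*}
The right side of the first equation is $O(|z|^{d-1})$. By \eqref{data} and Lemma \ref{jet}, $\psi=F+O(|z|^{d+1})$. Then, by \eqref{K}, the right side of the second equation is $\Delta_0K+O(|z|^{2d-1})$. By \eqref{data} and Lemma \ref{jet} again, $w=K+O(|z|^{2d+1})$. Thus on a small cube $\{\max|z_i|\le r\}$,
\begin{equation}\label{orders}
c|z|^{2d}\le a_1\le\tfrac14,\qquad|Df|\le C|z|^{d-1}.
\end{equation}

\emph{Step 3.} For $0<t\le1$, introduce the orthonormal coordinates
\[
x=(a\cos t+z_1\sin t,\ z'),\qquad y=(z_1\cos t-a\sin t,\ f)
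\]
on the ambient space of this minimal graph. Then
\[
\mu:=\frac{\partial x_1}{\partial z_1}=a_1\cos t+\sin t>0,\qquad\mu\ge c|z|^{2d}.
\]
Since $\pm a(\pm r,0)>0$, there is $R>0$ independent of $t$ such that $\pm x_1(\pm r,z')\ge R$ for $|z'|\le R$. So over $B_R(0)$ the submanifold is the graph $y=u_t(x)$ of an analytic solution of \eqref{mss}. The maps $u_t$ are uniformly bounded.

As $\partial y_1/\partial z_1\ge1/4$, we have $|Du_t|\ge1/(4\mu)$. In particular $|Du_t(0)|\ge1/(4\sin t)\to\infty$. Finally,
\[
dz_1=\mu^{-1}\Big(dx_1-\cos t\sum_{k\ge2}a_k\,dx_k\Big),\qquad dz_k=dx_k\quad(k\ge2).
\]
So each $dz_i\wedge dz_j$ has norm at most $C/\mu$ in the $x$ coordinates. By \eqref{orders},
\[
|\wedge^2Du_t|=|dy_1\wedge dy_2|\le\frac{C|Df|}\mu\le C\mu^{\frac{d-1}{2d}-1}\le C|Du_t|^{\frac12+\frac1{2d}},
\]
with $C$ independent of $t$. This gives \eqref{hyp2} and completes the proof.
\end{proof}

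\end{document}
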